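\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{\textbf{Two Heavy Balls and the Maximum Number of Collisions in Hard Ball Systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract} {\small\ We prove that $n$ elastic balls of arbitrary radii in $\mathbb R^d$ collide at most $R^{C_dn}$ times, where $R$ is the total mass of all balls but the heaviest, in units of the lightest mass. A single heavy ball therefore does not enter the bound. We also prove that for $d\geqslant3$ two heavy balls suffice to attain it, up to the constant in the exponent, when their mass is at least $n^2$. In fact two balls of mass at most $M$, together with $n-2$ balls of nearly unit mass, can undergo $(M/n)^{(n-6)/24}$ collisions.}

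\section{Introduction}

Let $n$ hard balls with arbitrary masses and radii move in $\mathbb R^d$, with no walls, and collide elastically. Trajectories on which a ball takes part in two collisions at once are excluded. The number of collisions is finite \cite{Vas,Gal81,BFK98}, and we ask how large it can be.

On a line the radii play no role. Bounds in terms of the masses go back to Sinai \cite{Sin} and Gal'perin \cite{Gal81}. Chen \cite{Chen}, proving a conjecture of Murphy and Cohen \cite{MC}, showed that the maximum is $n(n-1)/2$ when the sequence of masses is log-concave. In higher dimensions the first uniform bounds are due to Burago, Ferleger and Kononenko \cite{BFK98}. Their later bound \cite{BFK02},
$$\bigl(400\,n^2\,m_{\max}/m_{\min}\bigr)^{2n^4},$$
holds for all radii, and we know of no published improvement in this generality. For identical balls Burdzy \cite{Bur} obtained the bound $n^{C_dn}$. Examples with $2^{\lfloor n/2\rfloor}$ collisions were found by Burago and Ivanov \cite{BI} for $d\geqslant3$ and by Qiu \cite{Qiu} for $d=2$. These results leave open the true order of a bound depending on the masses alone, and which distributions of mass produce many collisions.

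We label the balls so that $m_1\geqslant m_2\geqslant\dots\geqslant m_n$, and put
$$R=\frac{m_2+\dots+m_n}{m_n}.$$

\begin{mainthm}
\textup{(a)} For all $d\geqslant1$, $n\geqslant3$ and all radii, the number of collisions is at most
$$n\,\bigl(2^{17}d^2n^3R^4\bigr)^{3\cdot6^dn}\leqslant R^{C_dn},$$
where $C_d$ depends only on $d$.

\textup{(b)} There is an absolute constant $C$ with the following property. If $d\geqslant3$, $n\geqslant7$ and $M\geqslant Cn$, then some system of $n$ balls in $\mathbb R^d$ with
$$m_1\leqslant M,\qquad m_3\leqslant1+C(n/M)^{2/7},\qquad m_n=1$$
undergoes at least $(M/n)^{(n-6)/24}$ collisions.
\end{mainthm}

\noindent\textit{Remark.} Fix $d\geqslant3$, and let $n$ be large and $M\geqslant n^2$. Let $N_h$ be the maximum number of collisions over all radii and all masses in $[1,M]$, at most $h$ of which exceed $2$. The theorem gives
$$\log N_1=O(n\log n)\ \text{ uniformly in }M,\qquad \log N_h\asymp n\log M\ \text{ for every }h\geqslant2 .$$
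Thus the order of $\log N_h$ is determined for every $h\geqslant2$, and two heavy balls are as effective as any number of them. By (b), the growth is superexponential as soon as $M/n\to\infty$. For equal masses, (a) extends Burdzy's bound to arbitrary radii.

Part (b) starts from the fact that a light ball between two heavy ones bounces about $\sqrt M$ times \cite{Gal03}. We arrange that about $n/3$ small groups of light balls all bounce between the \emph{same} two heavy balls. Each group reaches them through two shared chains, which are bent so that its recoil is exactly invisible to the other groups. Weak couplings, as in \cite{BI}, then make the numbers of bounces multiply. The proof of (a) rests on a weighted relative of Chen's inversion number and on a repeated subdivision of time.

The theorem does not close the gap for identical balls, and we do not prove (b) in the plane. The masses in (b) are tuned and the radii are very unequal, so for the comparison it is essential that (a) does not involve the radii.

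\section{Proof of Part (a)}

Normalize $m_n=1$. Let $x_i,v_i,r_i$ be the centre, velocity and radius of ball $i$, and write
$$y_{ij}=x_i-x_j,\qquad w_{ij}=v_i-v_j,\qquad r_{ij}=r_i+r_j .$$
In a collision of $i$ and $j$ we have $y_{ij}=r_{ij}\nu$ with $|\nu|=1$, and the momenta of the two balls change by $\pm\lambda\nu$ with $\lambda>0$. For a bounded open time interval $I$, let $\Lambda(I)$ be the sum of the impulses $\lambda$ in $I$. During $I$ every velocity changes by at most $\Lambda(I)$. A star denotes the value at a time $t^*$ which is not a collision time.

The first lemma says that small changes of velocity force a small total impulse, however large the velocities are. (A bound for the total impulse in terms of the energy is due to Serre \cite{Ser}.)

\begin{lemma}
If $t^*\in I$ and $|v_i-v_i^*|\leqslant\varepsilon$ on $I$ for all $i$, then $\Lambda(I)\leqslant32dR^2\varepsilon$.
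\end{lemma}

\begin{proof}
Put $c_1=\min(m_1,3R)$ and $c_i=m_i$ for $i\geqslant2$. Let $\xi_i$ be the first coordinate of $x_i$, and let square brackets denote jumps. Consider
$$T=\sum_{i<j}c_ic_jT_{ij},\qquad T_{ij}=\sum_{t\in I}\sgn(\xi_i-\xi_j)\,[\dot\xi_i-\dot\xi_j].$$

We claim that $T_{ij}\leqslant8\varepsilon$. If $|\dot\xi_i^*-\dot\xi_j^*|>2\varepsilon$, then $\xi_i-\xi_j$ is strictly monotone, so $T_{ij}$ consists of at most two telescoping sums, each at most $4\varepsilon$. Otherwise the slopes of $|\xi_i-\xi_j|$ lie in $[-4\varepsilon,4\varepsilon]$. At every time the jump of this slope is at least the corresponding term of $T_{ij}$, and the claim follows again. Hence $T\leqslant8\varepsilon(3R^2+R^2/2)$.

On the other hand, $T=\sum_t\sum_ic_i\sigma_i[\dot\xi_i]$, where $\sigma_i=\sum_kc_k\sgn(\xi_i-\xi_k)$. Let $\nu^1$ be the first coordinate of $\nu$. A collision with $\xi_i>\xi_j$ contributes
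$$\lambda|\nu^1|\Bigl(\frac{c_i}{m_i}\sigma_i-\frac{c_j}{m_j}\sigma_j\Bigr).$$
If $c_i=m_i$ and $c_j=m_j$, the bracket is at least $c_i+c_j\geqslant1$. If $j=1$ and $c_1=3R$, then $\sigma_i\geqslant2R$ and $|\sigma_1|\leqslant R$, so it is at least $R\geqslant1$. The case $i=1$ is symmetric. Thus $\sum\lambda|\nu^1|\leqslant32R^2\varepsilon$, and we sum over the $d$ coordinates.
\end{proof}

Put $\delta=2^{-11}d^{-2}R^{-4}$ and $\eta=\delta/(32n)$.

\begin{lemma}
If $t^*\in I$ and $\Lambda(I)>0$, then some collision in $I$, say of $i$ and $j$ at time $t$, satisfies $\sgn(t^*-t)\,\nu\cdot w_{ij}^*\geqslant\delta\Lambda(I)$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be the maximum of $|v_i(t')-v_i^*|$ over $i$ and $t'\in I$. By time reversal we may assume that it is attained at a time $t'>t^*$. Conservation of energy gives
$$\frac{\varepsilon^2}2\leqslant\frac12\sum_im_i|v_i(t')-v_i^*|^2=-\sum_im_iv_i^*\cdot(v_i(t')-v_i^*)=-\sum\lambda\,\nu\cdot w_{ij}^*,$$
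the last sum being over the collisions in $(t^*,t')$. So one of them has $-\nu\cdot w_{ij}^*\geqslant\varepsilon^2/(2\Lambda(I))$. Now apply Lemma 1.
\end{proof}

We subdivide an interval $I$ in two stages. First remove the times of the first and the last collision in $I$ of every pair. From each remaining open interval $I'$ remove at most $1/\eta$ further times, so that each resulting open interval has total impulse at most $\eta\Lambda(I')$. This produces at most
$$B=n^2(1+1/\eta)\leqslant2^{17}d^2n^3R^4$$
intervals, to which we apply the same procedure again.

\begin{lemma}
No interval of generation $3\cdot6^dn$ contains a collision.
\end{lemma}

\begin{proof}
Let $I_0\supset I_0'\supset I_1\supset I_1'\supset\dots\supset I_D$ be successive intervals with $\Lambda(I_D)>0$, and fix $t^*\in I_D$. Put
$$\Lambda_k=\Lambda(I_k),\qquad\Lambda_k'=\Lambda(I_k'),\qquad\gamma_k=\Lambda_k|I_k| .$$
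Then $\Lambda_{k+1}\leqslant\eta\Lambda_k'$ and $\gamma_{k+1}\leqslant\eta\gamma_k$. Call a pair \emph{fast at level $k$} if $|w^*|>8\Lambda_k$; we omit the indices of the pair when it is clear.

Suppose that a pair collides in $I_k'$. By construction it also collides at times $a,b\in I_k$ with $I_k'\subset(a,b)$. On $I_k$ we have $|w-w^*|\leqslant2\Lambda_k$. Comparing $y^*$ with the linear interpolation of $y(a)$ and $y(b)$, we obtain
\begin{equation}\label{gap}
|y^*|\leqslant r+2\gamma_k .
\end{equation}
Since $\nu\cdot w$ changes sign at a collision, $|y\cdot w^*|\leqslant2\Lambda_kr$ at the times $a$ and $b$. If the pair is fast, then $y\cdot w^*$ increases on $I_k$ at a rate of at least $\frac34|w^*|^2$. Therefore a fast pair colliding in $I_k'$ satisfies
\begin{equation}\label{fast}
|y^*\cdot w^*|\leqslant2\Lambda_kr,\qquad |w^*|\,|I_{k+1}|\leqslant r,\qquad r\geqslant8\gamma_{k+1}.
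\end{equation}

For each $k<D$ apply Lemma 2 to $I_k'$. It gives a pair $\{i_k,j_k\}$, which we name so that $r_{i_k}\leqslant r_{j_k}$. For this pair
\begin{equation}\label{wit}
|w^*|\geqslant\delta\Lambda_k'\geqslant32n\Lambda_{k+1}.
\end{equation}
If it is fast at level $k$, the monotonicity of $y\cdot w^*$ and the sign in Lemma 2 also give
\begin{equation}\label{wit2}
|y^*\cdot w^*|\geqslant\delta\Lambda_k'r\geqslant32n\Lambda_{k+1}r .
\end{equation}

Consider first the levels $k$ at which $\{i_k,j_k\}$ is not fast. The components of the graph of pairs with $|w^*|\leqslant8\Lambda_k$ form a partition of the balls, which is refined as $k$ grows. Our pair lies in one component at level $k$ and, by \eqref{wit}, in two different components at level $k+1$. So there are at most $n-1$ such levels.

For the other levels, let $P_k$ be the partition into components of the graph of pairs with
$$|w^*|\leqslant8\Lambda_k\quad\text{and}\quad|y^*|\leqslant4\gamma_k .$$
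Within a class of $P_k$ we have $|w^*|\leqslant8n\Lambda_k$ and $|y^*|\leqslant4n\gamma_k$. These partitions are nested, so they contain fewer than $2n$ distinct classes altogether. Assign to the level $k$ the class of $i_k$ in $P_{k+1}$. We show that a given set $X$ is assigned to at most $6^d+2$ levels. Let $k$ be the first of them, put $\gamma=\gamma_{k+2}$, and consider the levels $l\geqslant k+2$ to which $X$ is assigned.

\emph{There are at most $6^d$ different balls $j_l$.} By \eqref{wit}, $j_l\notin X$. Hence $\{i_l,j_l\}$ is not an edge of the graph defining $P_{k+1}$, although it collides in $I'_{k+1}$. If it is fast at level $k+1$, then $r\geqslant8\gamma$ by \eqref{fast}. If not, then $|y^*|>4\gamma_{k+1}$, and $r>2\gamma_{k+1}$ by \eqref{gap}. In both cases $r_{j_l}\geqslant\gamma$.

The centres of the balls of $X$ are within $4n\gamma_{l+1}\leqslant\gamma$ of each other. So if $|X|\geqslant2$, all their radii are at most $\gamma$. Fix $i\in X$ and put $\rho=\max(\gamma,r_i)$. Whether or not $X=\{i\}$, we have $r_{i_l}\leqslant\rho\leqslant r_{j_l}$. By \eqref{gap}, ball $j_l$ comes within $4\rho$ of $x_i^*$. It therefore contains a ball of radius $\rho$ lying within $6\rho$ of $x_i^*$, and comparing volumes proves the assertion.

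\emph{The balls $j_l$ are distinct.} Suppose that $l<l'$ and $j_l=j_{l'}=j$. Write $i=i_l$, $i'=i_{l'}$ and $r=r_{ij}$, so that $r_{i'j}\leqslant2r$. We have
$$y_{ij}^*\cdot w_{ij}^*=y_{i'j}^*\cdot w_{i'j}^*+y_{ii'}^*\cdot w_{ij}^*+y_{i'j}^*\cdot w_{ii'}^* .$$
By \eqref{fast}, the first term is at most $4\Lambda_{l+1}r$ in absolute value, and the second is at most $4n\Lambda_{l+1}|I_{l+1}||w_{ij}^*|\leqslant4n\Lambda_{l+1}r$. By \eqref{gap} and \eqref{fast}, $|y_{i'j}^*|\leqslant2r+2\gamma_{l+1}\leqslant3r$, so the third is at most $24n\Lambda_{l+1}r$. This contradicts \eqref{wit2}.

It follows that $D<n+2n(6^d+2)\leqslant3\cdot6^dn$.
\end{proof}

Start from an interval containing all collisions. By Lemma 3, each collision occurs at one of fewer than $B^{3\cdot6^dn}$ removed times, and fewer than $n$ collisions occur at any one time. Since $R\geqslant n-1\geqslant2$, this proves (a).

\section{Proof of Part (b)}

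It suffices to treat $d=3$. We use the wall coordinates of \cite{BI}. Let $A=(a_{xy})$ be a square matrix with unit diagonal. An \emph{$A$-trajectory} is a family of nonnegative piecewise linear functions $g_x$ with finitely many zeros, called collisions, no two of them simultaneous. The slopes change only at collisions, and at a zero of $g_x$ they obey
$$g_y'(t+)=g_y'(t-)-2a_{xy}\,g_x'(t-)\quad\text{for all }y.$$
In a \emph{generalized} trajectory, $g_x$ and $g_y$ may vanish simultaneously if $a_{xy}=a_{yx}=0$, and the jumps are then added. We say that $A$ \emph{admits $N$ collisions} if some $A$-trajectory has at least $N$ collisions. By \cite[Lemmas 3.3, 3.4, 3.7]{BI}:
\begin{itemize}
\item this property is open in $A$;
\item it is invariant under $a_{xy}\mapsto\lambda_ya_{xy}/\lambda_x$, for positive $\lambda_x$;
\item it follows from the existence of a generalized trajectory with $N$ collisions.
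\end{itemize}

Now take a configuration of balls, some of them touching, and write $u_X=1/m_X$. In the coordinates $\sqrt{m_X}\,x_X$, a contact of $X$ and $Y$ is a wall. If $\nu$ is the unit vector from $X$ to $Y$, the normal $\alpha$ of this wall has components $-\sqrt{u_X}\,\nu$ at $X$ and $\sqrt{u_Y}\,\nu$ at $Y$. Suppose that these normals are linearly independent and that the Gram matrix of the unit normals admits $N$ collisions. Then the balls have a trajectory with at least $N$ collisions. Indeed, under magnification the configuration space converges smoothly to its tangent cone, and a finite sequence of transversal, nonsimultaneous reflections persists under small perturbations; compare \cite[Lemma 2.2]{BI}.

Throughout, $k$ is a large odd integer and $\theta=\pi/(2k)$.

\subsection*{A matrix with many collisions}

\begin{lemma}
Let $A$ be the symmetric matrix with unit diagonal, indexed by $f_j,h_j,e_j$ $(1\leqslant j\leqslant L)$, whose only other nonzero entries are
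$$a_{f_jh_j}=-\frac{\cos\theta}{\sqrt2},\qquad a_{h_je_j}=-\frac1{\sqrt2},\qquad a_{e_jf_{j+1}}=-\delta_j .$$
If the $\delta_j>0$ are small enough, then $A$ is positive definite and admits $(k-2)^L$ collisions.
\end{lemma}

\begin{proof}
Each $3\times3$ diagonal block is positive definite, which gives the first assertion. A diagonal rescaling changes $a_{e_jf_{j+1}}$ to $-1$ and $a_{f_{j+1}e_j}$ to $-\delta_j^2$, and preserves the blocks. So it suffices to find a generalized trajectory for the limiting matrix, in which $a_{e_jf_{j+1}}=-1$ and $a_{f_{j+1}e_j}=0$. For this matrix later blocks do not affect earlier ones.

A \emph{bounce of level $j$} is a generalized trajectory of the blocks $j,\dots,L$ such that, for large $|t|$, we have $g_{f_j}=s|t|-b$ with $s,b>0$, while each other coordinate equals a positive constant, the same at both ends. We construct one with at least $(k-2)^{L-j+1}$ collisions by downward induction on $j$.

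Take the billiard trajectory in a plane wedge of angle $\theta$ that unfolds to a unit speed line parallel to one side, at distance $1$ from it. Let $G$ be the distance to that side and $F$ the distance to the other. The collisions occur at the times $-\cot l\theta$, $1\leqslant l\leqslant2k-1$, with normal speeds $\sin l\theta$. Odd $l$ give the zeros of $F$, and even $l$ those of $G$. For large $|t|$ we have $G=1$ and $F=|t|\sin\theta-\cos\theta$.

Write $t_i=-\cot2i\theta$ and $s=\sin2i\theta$, for $1\leqslant i\leqslant k-1$, and fix a small $\gamma>0$. Outside the intervals $|t-t_i|<\gamma/s$ put
$$g_{f_j}=F,\qquad g_{h_j}=(G-\gamma)/\sqrt2,\qquad g_{e_j}=\gamma .$$
Across each such interval the collision rule produces three collisions, with $h_j,e_j,h_j$. They occur at the times $t_i-\gamma/s$, $t_i$, $t_i+\gamma/s$, with speeds $s/\sqrt2$, $s$, $s/\sqrt2$. The two outer ones each lower the slope of $g_{f_j}$ by $s\cos\theta$, so the three functions rejoin the stated formulas. For $j=L$ this is the required bounce.

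For $j<L$, the slope of $g_{f_{j+1}}$ has to drop by $2\sin2i\theta$ at each $t_i$. Put
$$s_i=\frac{\sin(2i+1)\theta-(-1)^i\sin\theta}{\cos\theta},\qquad U_i=\tan\theta\,\frac{1-(-1)^i\cos2i\theta}{\sin2i\theta}.$$
Since $k$ is odd, $s_0=s_{k-1}=0$ and $U_1=U_{k-1}=1$. The numbers $s_1,\dots,s_{k-2}$ and $U_1,\dots,U_{k-1}$ are positive, and direct computation gives
$$s_{i-1}+s_i=2\sin2i\theta,\qquad U_i+U_{i+1}=s_i(t_{i+1}-t_i).$$
Let $U$ equal $1$ outside $[t_1,t_{k-1}]$. On $[t_i,t_{i+1}]$ let it fall from $U_i$ to $0$ and then rise to $U_{i+1}$, both at speed $s_i$. Then $U$ has the required jumps of slope, and it has $k-2$ zeros.

Let $g$ be a bounce of level $j+1$, with constant $b$, and let $\beta>0$ be small. Near each zero $\tau$ of $U$ insert $\beta g(\beta'(t-\tau))$, choosing $\beta'$ so that the speed is the corresponding $s_i$. Elsewhere put $g_{f_{j+1}}=U-\beta b$, and keep the later coordinates at $\beta$ times their constant values. The result is a bounce of level $j$ containing $k-2$ bounces of level $j+1$.
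\end{proof}

\subsection*{The configuration}

Fix $K\geqslant2$ and put
$$\epsilon=\theta/\sqrt2,\qquad\kappa=\epsilon^7/K,\qquad0<\delta<\kappa .$$
The symbols $O$ and $o$ refer to $k\to\infty$ and are uniform in $j$, $K$ and $\delta$.

We use balls $H_j$ with centres $x_j$, radii $r_j=\epsilon^{-2j}$ and inverse masses $u_j$, and pairs of balls $B_j,B_j'$. The contacts are
$$\ell_j=\{H_j,H_{j+2}\},\quad f_j=\{B_j,H_j\},\quad h_j=\{B_j,B_j'\},\quad e_j=\{B_j',H_{j+1}\}.$$
Thus the even and the odd $H_j$ form two chains, which point in nearly opposite directions. Let $n_j$ be the unit vector from $H_j$ to $H_{j+2}$. Let $\nu_j$ and $\nu_j'$ be the unit vectors from $B'_{j-1}$ and from $B_j$ to $H_j$. Put $\sigma_j=\angle(n_{j-2},\nu_j)$ and $o_j=x_j-r_jn_{j-2}$.

Along with the balls we define numbers $\kappa_j>0$, and we put
\begin{equation}\label{mass}
u_j=u_{j-2}+2\kappa_j\quad(j\geqslant2),\qquad\zeta_j=\sqrt{1-\kappa_j/u_j}.
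\end{equation}
The number $1/\kappa_j$ will be the effective mass of $H_j$, together with the chain beyond it, in the direction $n_{j-2}$.

To begin, place $H_0$ and $H_1$ with a gap $\epsilon^2$ between them. Let $n_{-1}=-n_0$ be the unit vector from $H_0$ to $H_1$. Choose any $\nu_1$ with $\sigma_1=\epsilon^3$, and put $u_0=u_1=1$ and $\kappa_1=\kappa_2=\kappa$. Before step $j$, where $1\leqslant j\leqslant K$, the balls up to $H_j$ and $B'_{j-1}$ have been placed, and $n_{j-1}$, $\nu_j$, $\kappa_{j+1}$ are known. We maintain the following properties.
\begin{itemize}
\item[(i)] The point $o_j$, and all balls other than $H_{j-1}$ and $H_j$, lie within $3\epsilon r_{j-1}$ of the point $x_{j-1}-r_{j-1}n_{j-1}$.
\item[(ii)] $\epsilon^3/2\leqslant\sigma_j\leqslant2\epsilon^3$. For all indices defined so far, $|n_i-(-1)^in_0|\leqslant\epsilon^3$ and $\kappa/2\leqslant\kappa_i\leqslant2\kappa$. In particular $u_i=1+O(\epsilon^7)$.
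\end{itemize}

\emph{Step $j$.} Take $r_j$ as the unit of length and write $\omega=n_{j-2}$. Place $H_{j+1}$ so that it touches $H_{j-1}$ in the direction $n_{j-1}$. By (i) and (ii), the point of contact is
$$o_{j+1}=o_j-2\epsilon^2\omega+O(\epsilon^3).$$
The tangent plane at this point strictly separates $H_{j+1}$ from $H_j$ and from all earlier balls except $H_{j-1}$.

Let $(X,Y)$ range over a small fixed square centred at $(1,1)$, and put $\varphi=X\epsilon$, $\psi=Y\epsilon$. Write $\nu_j=\omega\cos\sigma_j+p\sin\sigma_j$, where $p\perp\omega$ is a unit vector. Choose a unit vector $q\perp\omega$, continuously in $X$, so that
\begin{equation}\label{pq}
u_j\bigl((p\cdot q)\sin\sigma_j\sin\varphi-(\zeta_j^{-2}-1)\cos\sigma_j\cos\varphi\bigr)=-\delta .
\end{equation}
This is possible because \eqref{pq} prescribes a value $p\cdot q=O(\epsilon^3)$. It is here that the third dimension is used. Put
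$$\nu_j'=\omega\cos\varphi+q\sin\varphi,\qquad\chi=\omega\cos\psi+q\sin\psi .$$

Take $B_j$ and $B_j'$ of a common radius $\rho$. Let $B_j$ touch $H_j$ at the point $x_j-\nu_j'$, and let $B_j'$ touch $B_j$, with $\chi$ pointing from $B_j'$ to $B_j$. Within distance $O(\epsilon)$ of $o_{j+1}$, the surface of $H_{j+1}$ is $O(\epsilon^4)$-close to the plane through $o_{j+1}$ normal to $\omega$. Hence $B_j'$ touches $H_{j+1}$ for a radius
$$\rho=\tfrac14\bigl(2+X^2/2+o(1)\bigr)\epsilon^2,$$
which depends continuously on $(X,Y)$. This defines $\nu_{j+1}$, and we have
$$\sigma_{j+1}=(X+o(1))\epsilon^3,\qquad\psi':=\angle(-\chi,\nu_{j+1})=\psi+O(\epsilon^3).$$

No other contacts or overlaps arise. Indeed, $B_j$ and $B_j'$ are at distance $(X+o(1))\epsilon$ from $o_j$, while all earlier balls except $H_j$ lie within $O(\epsilon^2)$ of $o_j$. Also, the tangent planes at the contacts $f_j$ and $e_j$ separate $B_j'$ from $H_j$ and $B_j$ from $H_{j+1}$.

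Now put
$$\kappa'=u_j\Bigl(1-\frac{\cos^2\varphi}{\zeta_j^2}\Bigr)=(X^2+o(1))\epsilon^2,\qquad
\kappa''=u_{j+1}\Bigl(1-\frac{\cos^2\sigma_{j+1}}{\zeta_{j+1}^2}\Bigr)=O(\epsilon^6),$$
and give $B_j$ and $B_j'$ the inverse masses
\begin{equation}\label{mass2}
u=u_j-2\kappa',\qquad u'=u_{j+1}-2\kappa''.
\end{equation}
We choose $(X,Y)$ so that
\begin{equation}\label{tune}
\frac{2u'^2\cos^2\psi'}{(u+u')(u'+\kappa'')}=1,\qquad
\frac{2u^2\cos^2(\varphi-\psi)}{(u+u')(u+\kappa')}=\cos^2\theta .
\end{equation}
Expanded to order $\epsilon^2$, these equations read
$$X^2-Y^2=o(1),\qquad 2X^2+(X-Y)^2=2+o(1),$$
with error terms continuous in $(X,Y)$. The limiting system has the nondegenerate solution $(1,1)$. By degree theory, \eqref{tune} has a solution in the square for all large $k$.

Finally, define a vector $z_j$ by
\begin{equation}\label{z}
z_j\cdot\omega=\zeta_j,\qquad z_j\cdot\nu_j=\frac{\cos\sigma_j}{\zeta_j},\qquad z_j\cdot\nu_j'=\frac{\cos\varphi}{\zeta_j},
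\end{equation}
and put
$$n_j=z_j/|z_j|,\qquad\kappa_{j+2}=u_j\bigl(|z_j|^{-2}-1\bigr).$$
The vectors $p,q$ are nearly orthogonal, and $\zeta_j^{-1}-\zeta_j=O(\kappa)$. So the component of $z_j$ orthogonal to $\omega$ is $O(\kappa\epsilon^{-3})$. Hence
$$|n_j-n_{j-2}|=O(\epsilon^4/K),\qquad\kappa_{j+2}=\kappa_j\bigl(1+O(\epsilon/K)\bigr).$$
As there are only $K$ steps, (ii) persists. Property (i) for the next step follows from the positions found above.

After step $K$, attach $H_{K+2}$ to $H_K$ as at the start of a step, and delete $B_K$ and $B_K'$. Replace the inverse masses of $H_{K+1}$ and $H_{K+2}$ by $\kappa_{K+1}$ and $\kappa_{K+2}$. These are the two heavy balls. There are now $3K+1$ balls, and all the others have mass $1+O(\epsilon^2)$.

\subsection*{The chains act as mirrors}

Let $x=\{P,H_j\}$ be one of the walls $\ell_{j-2},e_{j-1},f_j$. Denote by $\bar\alpha_x$ the component of its normal $\alpha_x$ orthogonal to the normals of $\ell_j,\ell_{j+2},\dots$. For the last walls $\ell_{K-1},\ell_K$ of the two chains this means $\bar\alpha_x=\alpha_x$, and we put $\bar\alpha_{h_j}=\alpha_{h_j}$. Let
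$$Q_j(\nu,\nu')=u_j\bigl(\nu\cdot\nu'-(z_j\cdot\nu)(z_j\cdot\nu')\bigr).$$

Let $j\leqslant K$, and let $x,x'$ be two different walls of this kind at $H_j$, with directions $\nu,\nu'$. We claim that
\begin{equation}\label{Q}
|\bar\alpha_x|^2=u_P+Q_j(\nu,\nu),\qquad(\bar\alpha_x,\bar\alpha_{x'})=Q_j(\nu,\nu').
\end{equation}
Indeed, by downward induction $|\bar\alpha_{\ell_j}|^2=u_j+\kappa_{j+2}=u_j/|z_j|^2$. Therefore
\begin{equation}\label{rec}
\bar\alpha_x=\alpha_x+|z_j|^2(\nu\cdot n_j)\,\bar\alpha_{\ell_j},
\end{equation}
which gives \eqref{Q}. The induction continues because $Q_j(n_{j-2},n_{j-2})=\kappa_j$.

By \eqref{z} and \eqref{pq},
$$Q_j(n_{j-2},\nu_j)=Q_j(n_{j-2},\nu_j')=0,\qquad Q_j(\nu_j,\nu_j')=-\delta .$$
The quantities $\kappa'$ and $\kappa''$ of step $j$ equal $Q_j(\nu_j',\nu_j')$ and $Q_{j+1}(\nu_{j+1},\nu_{j+1})$. We draw two conclusions.

First, $\bar\alpha_{e_{j-1}}$ and $\bar\alpha_{f_j}$ are orthogonal to $\bar\alpha_{\ell_{j-2}}$, and hence to the normals of \emph{all} chain walls. Iterating \eqref{rec} shows that they are also orthogonal to the vectors $\bar\alpha_e,\bar\alpha_f$ belonging to any other $H_i$. Together with \eqref{tune}, this shows that the unit vectors along $\bar\alpha_{f_j},\bar\alpha_{h_j},\bar\alpha_{e_j}$ have exactly the Gram matrix $A$ of Lemma 4, with $L=K-1$ and $0<\delta_j<2\delta$. Fix $\delta$ so small that the lemma applies. The chain normals are linearly independent and $A$ is positive definite, so all the contact normals are linearly independent.

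Second, \eqref{mass}, \eqref{mass2} and \eqref{Q} give $|\bar\alpha_x|^2=\frac12|\alpha_x|^2$ for each wall $x$ in \eqref{Q}. Let $x_0$ be one of the walls $e_j,f_j$, and let $x_1,\dots,x_s$ be the chain walls leading from it to a heavy ball. By \eqref{rec}, consecutive unit normals in this sequence have scalar product $-\frac12$, except for the last two, whose product is $-1/\sqrt2$. These walls thus generate a finite reflection group of type $B$. (For the tuning of masses to a reflection group, see \cite{OJ}.)

Use the distances to the walls as coordinates in the tangent cone. Suppose that all chain coordinates are constant and equal to a small $\gamma>0$, and that $x_0$ is hit with speed $v$. By the collision rule, the walls $x_1,\dots,x_s$ are then hit in turn. Just before the last of these collisions, the slopes of $g_{x_{s-1}}$ and $g_{x_s}$ are $v$ and $-\sqrt2\,v$, and those of the earlier $g_{x_i}$ vanish. This collision therefore reverses all these slopes, and the coordinates $g_{x_0},\dots,g_{x_s}$ retrace their paths. After the collisions
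$$x_0,x_1,\dots,x_s,\dots,x_1,x_0,$$
which take time $O(\gamma/v)$, the chain coordinates involved are again constant and equal to $\gamma$. The total change of velocity is the reflection along $\bar\alpha_{x_0}$.

Only one other chain coordinate is affected, that of the wall $\ell$ preceding $x_1$, if there is one. Its normal has positive scalar product with $\alpha_{x_0}$ and is orthogonal to $\bar\alpha_{x_0}$. So $g_\ell$ increases between the first two collisions, decreases by the same amount between the last two, and is constant otherwise. Thus $\ell$ is not hit, and it too returns to rest at $\gamma$.

Take the $A$-trajectory given by Lemma 4, rescaled to the lengths of the vectors $\bar\alpha_x$. Its collisions are finitely many, transversal and nonsimultaneous. For small $\gamma$ it is therefore followed by a trajectory in the tangent cone, in which each collision with $e_j$ or $f_j$ is replaced by a round trip as above. Consequently our $3K+1$ balls have a trajectory with at least $(k-2)^{K-1}$ collisions.

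It remains to choose the parameters. Rescale the masses so that the least is $1$. The light masses are then $1+O(k^{-2})$, and the heavy ones are at most $3Kk^7$, since $\epsilon>1/k$. Given $n$ and $M\geqslant Cn$, take $K=\lfloor(n-1)/3\rfloor$, and let $k$ be the largest odd integer with $nk^7\leqslant M$. Add at most two distant balls of unit mass. If $C$ is large enough, all the requirements on the masses hold and $k-2\geqslant(M/n)^{1/8}$. Since $K-1\geqslant(n-6)/3$, this proves (b).

\begin{thebibliography}{99}
\bibitem{BFK98} D. Burago, S. Ferleger, A. Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, Ann. of Math. 147 (1998), 695--708.
\bibitem{BFK02} D. Burago, S. Ferleger, A. Kononenko, Collisions in semi-dispersing billiard on Riemannian manifold, Topology Appl. 122 (2002), 87--103.
\bibitem{BI} D. Burago, S. Ivanov, Examples of exponentially many collisions in a hard ball system, Ergodic Theory Dynam. Systems 41 (2021), 2754--2769.
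\bibitem{Bur} K. Burdzy, An improved upper bound on the number of billiard ball collisions, arXiv:2107.10362.
\bibitem{Chen} L. Chen, Proof of Murphy-Cohen conjecture on one-dimensional hard ball systems, arXiv preprint, January 2006.
\bibitem{Gal81} G. A. Gal'perin, On systems of locally interacting and repelling particles moving in space, Trudy Moskov. Mat. Obshch. 43 (1981), 142--196.
\bibitem{Gal03} G. Galperin, Playing pool with $\pi$, Regul. Chaotic Dyn. 8 (2003), 375--394.
\bibitem{MC} T. J. Murphy, E. G. D. Cohen, On the sequences of collisions among hard spheres in infinite space, in: Hard Ball Systems and the Lorentz Gas, Springer, 2000, 29--49.
\bibitem{OJ} M. Olshanii, S. G. Jackson, An exactly solvable quantum four-body problem associated with the symmetries of an octacube, New J. Phys. 17 (2015), 105005.
\bibitem{Qiu} H. Qiu, Example of exponentially many collisions of identical hard disks in the plane, arXiv:2610.14282.
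\bibitem{Ser} D. Serre, Hard spheres dynamics: weak vs hard collisions, arXiv:2002.09157.
\bibitem{Sin} Ya. G. Sinai, Billiard trajectories in a polyhedral angle, Uspekhi Mat. Nauk 33 (1978), 229--230.
\bibitem{Vas} L. N. Vaserstein, On systems of particles with finite-range and/or repulsive interactions, Comm. Math. Phys. 69 (1979), 31--56.
\end{thebibliography}

\end{document}
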